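\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\half}{\tfrac12}

\title[Simultaneous non-vanishing for $GL_n\times GL_2$]{Simultaneous non-vanishing of central values for $GL_n\times GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

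\begin{document}
\begin{abstract}
Let $\Pi_1,\dots,\Pi_t$ be conjugate self-dual cuspidal representations of general linear groups, of any degrees and over any CM fields, each having distinct non-zero integral exponents at infinity. We show that for a positive density of primes $N$ there is one newform $f$ of weight $2$ and level $N$ with $L(\frac12,\Pi_i\times f)\ne0$ for every $i$. The proof evaluates a pullback of the Hermitian Ikeda lift of $f$ modulo an Eisenstein prime.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Pi$ be a cuspidal representation of $GL_n$ over a number field. A basic problem is to find a cuspidal representation $\sigma$ of small degree, of the self-dual type opposite to that of $\Pi$, such that $L(\frac12,\Pi\times\sigma)\neq0$. The simultaneous problem asks for one $\sigma$ which works for finitely many given $\Pi$.

For twists by $GL_2$, the method of moments applies in low degree. Li \cite{Li} treated $GL_3$ and $GL_1$ together, and Blomer, Li and Miller \cite{BLM} treated one self-dual form on $GL_4$. For conjugate self-dual $\Pi$, Jiang and Zhang \cite{JZ} found character twists when $n\le4$. They obtained twists in general degree from conjectures on Fourier coefficients of cusp forms, and asked for a proof without these conjectures. The $p$-adic method \cite{DJR} gives simultaneous results in large degree. It needs ordinarity and a second critical point, and its twists are not self-dual.

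In this paper we solve the simultaneous problem for regular conjugate self-dual representations, with no bound on their number or degrees and no condition at the finite places.

Let $E$ be a CM field. We call a cuspidal representation $\Pi$ of $GL_n(\A_E)$ \emph{regular} if $\Pi^c\simeq\Pi^\vee$ and its parameter at each complex place is $\bigoplus_{j=1}^n(z/\bar z)^{a_j}$ with distinct $a_j\in\frac12\Z$. The $a_j$ are its \emph{exponents}. Every cohomological conjugate self-dual cuspidal representation is regular. We call $\Pi$ \emph{critical} if it is regular and all its exponents are non-zero integers.

Let $\fl$ be a place of $\overline\Q\subset\C$ above a prime $\ell$, with valuation ring $\OO_\fl$. A newform $f=\sum a_mq^m\in S_2(\Gamma_0(N))$ of prime level $N$ is \emph{$\fl$-Eisenstein} if $a_p\equiv1+p\pmod\fl$ for all primes $p\ne N$. By Mazur \cite[II.9.7]{Ma}, such a form exists whenever $\ell\ge5$ and $N\equiv1\pmod\ell$. The form $f$ has a base change to every totally real field \cite[Theorem 1.2]{D}, hence a base change $f_E$ to $E$. We write $L(s,\Pi\times f)$ for the Rankin--Selberg $L$-function of $\Pi$ and $f_E$.

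\begin{theorem}\label{main}
For $1\le i\le t$, let $E_i$ be a CM field and let $\Pi_i$ be a critical cuspidal representation of $GL_{n_i}(\A_{E_i})$. For infinitely many primes $\ell$ there are a place $\fl\mid\ell$ and a set $\mathcal N$ of primes $N\equiv1\pmod\ell$, of positive density, such that every $\fl$-Eisenstein newform $f$ of level $N\in\mathcal N$ satisfies
$$L(\half,\Pi_1\times f)\cdots L(\half,\Pi_t\times f)\neq0 .$$
\end{theorem}

\begin{corollary}\label{real}
The same conclusion holds for any finite set of self-dual cuspidal representations over totally real fields whose exponents at each real place are distinct non-zero integers. In particular, let $g_1,\dots,g_t$ be non-CM newforms with trivial character and pairwise distinct weights. Then for a positive density of primes $N$ there is a newform $f\in S_2(\Gamma_0(N))$ with $L(\frac12,g_i\times g_j\times f)\ne0$ for all $i\ne j$.
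\end{corollary}

\begin{corollary}\label{rank}
Let $\Pi_1,\dots,\Pi_t$ be regular cuspidal representations over a CM field $E$, all of whose exponents lie in one class $\alpha+\Z$. Let $m\ge2$ be even. Then there are infinitely many regular cuspidal representations $\sigma$ of $GL_m(\A_E)$, with exponents in $\alpha+\frac12+\Z$ and no two of them twists of each other, such that $L(\frac12,\Pi_i\times\sigma)\ne0$ for all $i$.
\end{corollary}

To prove the theorem we reduce to odd $n$ and descend $\Pi$ to a cuspidal representation $\pi$ of a unitary group $H$ in $n$ variables. For an automorphic form $\FF$ on $U(n,n)$ and $\varphi_1,\varphi_2\in\pi$, put
\begin{equation}\label{period}
\mathcal P(\FF)=\int_{[H]\times[H]}\FF(\iota(h_1,h_2))\,\varphi_1(h_1)\overline{\varphi_2(h_2)}\,dh_1dh_2,
\end{equation}
where $[H]$ is the adelic quotient and $\iota:H\times H\to U(n,n)$ is the doubling embedding. If $\FF$ is an Ikeda lift of $f$, then $\mathcal P(\FF)\ne0$ forces $L(\frac12,\Pi\times f)\ne0$ (Proposition \ref{central}). If $f$ is Eisenstein, a suitable lift is congruent to a Siegel Eisenstein series. The period of that series is a fixed non-zero multiple of $L(1,\Pi)$ times an explicit factor at $N$. The resulting criterion (Proposition \ref{key}) is a congruence condition on $N$ alone, so it can be imposed for all the $\Pi_i$ together.

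\begin{remark}
Pullbacks of Ikeda lifts, their study through the orbits on a flag variety at one finite place, and their conjectural relation with $L$-values are due to Ikeda \cite{Ik1}; see also \cite{AK,At}. Eisenstein congruences were used for non-vanishing by Mazur \cite{Ma}, and a congruence like ours for $n=1$ is due to Kriz \cite{Kr}. The detection of a central value by a residue follows Ginzburg, Jiang and Rallis \cite{GJR}. Our sections at $N$ are of the kind used at $p$ for $p$-adic $L$-functions \cite{EHLS}.
\end{remark}

\begin{remark}
Our primes $N$ split completely in the $E_i$. For such levels the exponent $0$ has to be excluded from Theorem \ref{main}: if $\Pi$ is the trivial character of an imaginary quadratic field, then $L(s,\Pi\times f)$ has root number $-1$. Corollary \ref{rank} allows the exponent $0$. We obtain nothing for odd $m$.
\end{remark}

\begin{remark}
Lemma \ref{descent} uses the endoscopic classification for unitary groups, for generic parameters only \cite{Mok,KMSW,CZ}.
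\end{remark}

Section 2 contains the facts we need on Hermitian modular forms and unitary groups, and Section 3 recalls the Ikeda type lift. Section 4 relates \eqref{period} to the central value, and Section 5 computes it modulo $\fl$. The theorem is proved in Section 6 and the corollaries in Section 7.

\section{Preliminaries}

\subsection{Unitary groups}
Let $E/F$ be a CM extension with quadratic character $\epsilon$, and fix a CM type. Let $\A=\A_F$, and let $\psi$ be the character of $\A/F$ with $\psi_v(x)=e^{2\pi ix}$ at the real places. We write $q_v$ for the residue cardinality at $v$, $a^*={}^t\bar a$, $B[a]=a^*Ba$, and $\Her$ for the space of Hermitian matrices of size $n$. In Sections 2--5 the integer $n$ is odd, and
$$\kappa=n+1 .$$
Let $G=\{g\in{\rm Res}_{E/F}GL_{2n}\mid gwg^*=w\}$, where
$$w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad m(a)=\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix},\qquad n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix}\quad(z\in\Her).$$
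The elements $m(a)n(z)$ form the Siegel parabolic subgroup $P$.

Let $T\in GL_n(E)$ be diagonal with $T^*=-T$. Let $V$ be the corresponding skew-Hermitian space and $H=U(V)=\{h\mid hTh^*=T\}$. We define $\iota:H\times H\to G$ by
\begin{equation}\label{iota}
\iota(h_1,h_2)=R\diag(h_1,h_2)R^{-1},\qquad R=\begin{pmatrix}(2T)^{-1}&-(2T)^{-1}\\1&1\end{pmatrix}.
\end{equation}
Then $\iota(h,h)\in P$, the set $P\iota(H,1)$ is open in $G$, and the lower block row of $\iota(h,1)$ is
\begin{equation}\label{row}
\big((h-1)T,\ \half(h+1)\big).
\end{equation}

Let $\mathfrak H$ be the product of the Hermitian upper half spaces over the real places. The coordinate subspaces on which $\sqrt{-1}\diag(T,-T)$ is positive and negative determine a maximal compact subgroup $K_\infty\subset G(F_\infty)$, hence a point $Z_0\in\mathfrak H$. It is a CM point, since a rational torus $U(1)^{2n}$ fixes it. We write $\mathfrak g$ for the complexified Lie algebra of $G(F_\infty)$.

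\subsection{Hermitian modular forms}
For $g=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in G(F_\infty)$ put
$$j(g,Z)=\prod_{v\mid\infty}\det(c_vZ_v+d_v),\qquad J(g,Z)=j(g,Z)^\kappa\prod_{v\mid\infty}(\det g_v)^{-\kappa/2}.$$
An automorphic form $\FF$ on $G(\A)$ is a \emph{modular form of weight $\kappa$} if
$$\FF(g_\infty g)=J(g_\infty,Z_0)^{-1}\FF_g(g_\infty Z_0)\qquad(g\in G(\A_f))$$
with $\FF_g$ holomorphic on $\mathfrak H$. We call it \emph{$\fl$-integral} if it is right invariant under $G(\OO_v)$ for $v\mid\ell$, and if the Fourier coefficients of $\FF_{m(a)}$ lie in $\OO_\fl$ for every $a\in GL_n(\A_{E,f})$ which is trivial at $\ell$. The next lemma is uniform in the level away from $\ell$.

\begin{lemma}\label{integral}
Let $\DD\in U(\mathfrak g)$. There are an integer $M_0\geq1$ and a finitely generated subgroup $\Omega\subset\C$ with the following property. If $\ell\nmid M_0$, if $\FF$ is $\fl$-integral of weight $\kappa$, and if $g\in G(\A_f)$ is trivial at $\ell$, then $(\DD\FF)(g)$ lies in the $\OO_\fl$-span of $\Omega$.
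\end{lemma}

\begin{proof}
Let $d$ be the order of $\DD$. Then $(\DD\FF)(g)$ is a fixed linear function of the $d$-jet of $\FF_g$ at $Z_0$. By Hilbert's Theorem 90 there is $a$, trivial at $\ell$, with $\det m(a)=\det g$. Strong approximation gives $\FF_g=\FF_{m(a)}|_\kappa\gamma$ for some $\gamma\in SU(n,n)(F)$ which is integral at $\ell$.

For $3\mid\nu$, let $X_\nu$ be the geometric component $\Gamma(\nu)\backslash\mathfrak H$ of the PEL moduli scheme of level $\nu$. It is smooth away from $2\nu\,{\rm disc}(E)$. Forms of weight $\kappa$ are sections of $\omega^{\kappa/2}$, where $\omega$ is the determinant of the Hodge bundle. We normalize this identification by the usual power of $2\pi i$, which does not depend on $\nu$. Assume $\ell\nmid6\,{\rm disc}(E)$. By the $q$-expansion principle (\cite[\S7.1.2]{L1}, \cite{L2}), $\FF_{m(a)}$ is a section over $\OO_\fl$ on some $X_\nu$ with $\ell\nmid\nu$. The element $\gamma$ acts on the prime-to-$\ell$ tower over $\OO_\fl$ and on $\omega$. So the same holds for $\FF_g$, after enlarging $\nu$.

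The image of $Z_0$ in $X_3$ is defined over a number field $k$, and it extends to a point over $\OO_k[1/M_0]$ for some multiple $M_0$ of $6\,{\rm disc}(E)$. The sections of $\omega^{\kappa/2}$ on the $d$-th infinitesimal neighbourhood of this point form a finitely generated $\OO_k[1/M_0]$-module. Fix generators of it. For $\ell\nmid M_0\nu$, the map $X_\nu\to X_3$ is finite \'etale over $\OO_\fl$. Hence $Z_0$ gives an $\OO_\fl$-point of $X_\nu$ with the same infinitesimal neighbourhood. The jet of $\FF_g$ is therefore an $\OO_\fl$-linear combination of the fixed generators, and their images in $\C$ generate the required $\Omega$.
\end{proof}

\subsection{Degenerate principal series}
Let $I_v(s)$ be the representation of $G(F_v)$ obtained by normalized induction from the character $m(a)n(z)\mapsto|\det a|_{E_v}^s$. For non-degenerate $B\in\Her(F_v)$ put
$$W_{B,v}(\Phi)=\int_{\Her(F_v)}\Phi(wn(z))\psi_v(-\tr Bz)\,dz,$$
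with the self-dual measure. This integral continues holomorphically to all $s$, and
\begin{equation}\label{levi}
W_{B,v}(m(a)\Phi)=|\det a|_{E_v}^{n/2-s}\,W_{B[a],v}(\Phi).
\end{equation}
We use three kinds of sections.

At a finite place $v\nmid2\,{\rm disc}(E)$ we have the spherical section $\Phi^\circ_{v,s}$. It satisfies
\begin{equation}\label{siegel}
W_{B,v}(\Phi^\circ_{v,s})=d_v(s)^{-1}P_{B,v}(q_v^{-2s}),\qquad d_v(s)=\prod_{i=0}^{n-1}L(2s+n-i,\epsilon_v^i).
\end{equation}
Here $P_{B,v}=0$ if $B$ is not integral, and $P_{B,v}=1$ if $B$ is unimodular. For integral $B$,
\begin{equation}\label{poly}
P_{B,v}(X)\in\Z[X],\qquad \deg P_{B,v}\le\ord_v\det B.
\end{equation}
This is read off from the Cho--Yamauchi formula for the Siegel series, proved in \cite[Theorem 3.5.1]{LZ} for inert $v$ and in \cite[\S2]{FYZ} also for split $v$.

At any finite place, a function $\phi\in C_c^\infty(\Her(F_v))$ defines a section $\Phi^\phi_{v,s}$ supported on the big cell, by $\Phi^\phi_{v,s}(wn(z))=\phi(z)$. Then $W_{B,v}(\Phi^\phi_{v,s})$ is the Fourier transform $\hat\phi(B)$.

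At infinity we take $\Phi_{\infty,s}(g)=J(g,Z_0)^{-1}|j(g,Z_0)|^{1-2s}$. The vector $\Phi_{\infty,1/2}$ is a lowest weight vector of weight $\kappa$. Since $\kappa>n-1$, the generalized Verma module $\mathcal H$ of this weight is irreducible and unitary. Thus $\Phi_{\infty,1/2}$ generates $\mathcal H$, and so does every non-zero modular form of weight $\kappa$.

\begin{lemma}\label{arch}
Suppose that a set of $n$ distinct non-zero integers is given at each real place. For suitable signatures of $T$, there are a discrete series representation $\pi_\infty$ of $H(F_\infty)$ with this infinitesimal character, $K$-finite vectors $u_1,u_2\in\pi_\infty$, and $\DD\in U(\mathfrak g)$ such that:
\begin{enumerate}
\item $\DD\Phi_{\infty,1/2}$ lies in a submodule of $\mathcal H|_{H\times H}$ isomorphic to $\pi_\infty^\vee\boxtimes\pi_\infty$;
\item the integral $Z_\infty(s)=\int_{H(F_\infty)}\DD\Phi_{\infty,s}(\iota(h,1))\langle\pi_\infty(h)u_1,u_2\rangle\,dh$ is holomorphic for ${\rm Re}\,s>0$, and $Z_\infty(\half)\neq0$.
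\end{enumerate}
\end{lemma}

\begin{proof}
We work at one place, where $H=U(r,r')$. The normal space at $Z_0$ to the domain of $H\times H$ is $M_r(\C)\oplus M_{r'}(\C)$. By \cite{JV}, the restriction of $\mathcal H$ is a direct sum of lowest weight modules indexed by the constituents of the symmetric algebra of this space. By Cauchy's formula the summands are $\sigma_{\mu,\mu'}\boxtimes\sigma_{\mu,\mu'}^\vee$, where $\mu,\mu'$ are partitions with at most $r,r'$ parts and $\sigma_{\mu,\mu'}$ has lowest $K$-type
$$\big(\tfrac\kappa2+\mu_1,\dots,\tfrac\kappa2+\mu_r;\ -\tfrac\kappa2-\mu'_{r'},\dots,-\tfrac\kappa2-\mu'_1\big).$$
As $\kappa=r+r'+1$, this is the holomorphic discrete series whose Harish-Chandra parameter consists of the numbers $\mu_i+r+1-i$ and $-(\mu'_i+r'+1-i)$. When $r,\mu,\mu'$ vary, every set of $n$ distinct non-zero integers occurs. We take $\pi_\infty=\sigma_{\mu,\mu'}^\vee$ with the required infinitesimal character, and choose $\DD$ with $\DD\Phi_{\infty,1/2}\neq0$ satisfying (1).

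We have $|\DD\Phi_{\infty,s}|\ll|j(\cdot,Z_0)|^{-n-2{\rm Re}\,s}$, locally uniformly in $s$. By \eqref{iota}, $|j(\iota(h,1),Z_0)|^2\asymp\det(1+hh^*)\ge1$. The function $|j(\iota(h,1),Z_0)|^{-n}$ is square integrable on $H$, because it is the restriction of a vector of the unitary representation $I_v(0)$ to an open orbit. So the Cauchy--Schwarz inequality gives the convergence of $Z_\infty(s)$.

The function $h\mapsto\DD\Phi_{\infty,1/2}(\iota(h,1))$ is square integrable, and it is non-zero by real analyticity. By (1) it is a sum of $K$-finite matrix coefficients of $\pi_\infty^\vee$. Its complex conjugate is a sum of such coefficients of $\pi_\infty$, and one of them gives $Z_\infty(\half)\ne0$.
\end{proof}

\subsection{Descent}
Regular cuspidal representations are tempered at every place \cite{Ca}. Conjugate self-dual Hecke characters with any prescribed integral exponents exist: take $x\mapsto\chi_1(x/\bar x)$, with $\chi_1$ an automorphic character of $U(1)$.

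\begin{lemma}\label{descent}
Let $\Pi_0$ be a critical cuspidal representation over a CM field $E_0$. There are a CM field $E$, a group $H$ as above, and an everywhere tempered cuspidal representation $\pi$ of $H(\A)$ such that:
\begin{enumerate}
\item $\pi_\infty$ is as in Lemma \ref{arch};
\item the base change $\Pi$ of $\pi$ is an isobaric sum of one or two critical cuspidal representations;
\item for every newform $f$ of weight $2$ and prime level, $L(\half,\Pi\times f)\neq0$ implies $L(\half,\Pi_0\times f)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Pi'=\Pi_0$ if its degree is odd. Otherwise put $\Pi'=\Pi_0\boxplus\chi$, where $\chi$ is a critical character whose exponents differ from those of $\Pi_0$. The archimedean parameters of the summands are multiplicity free and conjugate orthogonal, so the summands are conjugate orthogonal \cite{Mok}. Thus $\Pi'$ is a generic discrete parameter for unitary groups in an odd number $n$ of variables.

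Choose $T$ over $E_0$ with the signatures given by Lemma \ref{arch}. Its unitary group is quasi-split at all finite places. At each place choose a member of the local packet of $\Pi'$. We take the representation of Lemma \ref{arch} at infinity, and the unramified member, whose component group character is trivial, outside a finite set $S_0$.

Let $k$ be a real quadratic field which is split at the primes below $S_0$, and ramified at some prime where $E_0$ and $\Pi'$ are unramified. Put $E=E_0k$ and let $\Pi$ be the base change of $\Pi'$. Its summands remain cuspidal \cite{AC}. Above each place of $S_0\cup\infty$ lie two places, and we use the chosen member at both. Elsewhere we use the member with trivial character. The product of the local characters is then a square, so it is trivial on the global component group. By the multiplicity formula \cite{Mok,KMSW,CZ}, the tensor product $\pi$ occurs in the discrete spectrum. It is tempered everywhere, hence cuspidal \cite{Wa}.

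Finally, $L(s,\Pi\times f)$ is a product of Rankin--Selberg $L$-functions over $E_0$. All of them are holomorphic at $\half$, and one is $L(s,\Pi_0\times f)$.
\end{proof}

Until the end of Section 5 we fix $E,H,\pi,\Pi$ as in this lemma.

\section{Ikeda type lift for $U(n,n)$}

Let $f\in S_2(\Gamma_0(N))$ be a newform of prime level. Let $\tau$ and $\tau_E$ be its base changes to $F$ and $E$. They are tempered and are twists of the Steinberg representation above $N$. In particular $\tau$ is not dihedral and $\tau_E$ is cuspidal.

For $p\ne N$ let $x_p,y_p$ be the roots of $X^2-a_pX+p$, in either order. For a place $v\mid p$ of $F$ with $q_v=p^r$, put $x_v=x_p^r$ and $y_v=y_p^r$. Then
$$x_v=q_v^{1/2+s_v},\qquad y_v=q_v^{1/2-s_v}$$
with $s_v$ purely imaginary. The following lift is due to Ikeda \cite{Ik2} in level one over $\Q$, and to Yamana in general. We state it with trivial auxiliary Hecke character.

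\begin{theorem}[{\cite[Theorem 1.1 and \S\S3, 4, 11]{Y}}]\label{lift}
For each finite place $v$ there is a smooth representation $A_v$ of $G(F_v)$ with non-zero functionals $\mathfrak J_{B,v}$, indexed by the non-degenerate $B\in\Her(F_v)$, with the following properties.
\begin{enumerate}
\item $\mathfrak J_{B,v}(n(z)m(a)\Phi)=\psi_v(\tr Bz)\,\mathfrak J_{B[a],v}(\Phi)$.
\item If $v\nmid N$, then $A_v=I_v(s_v)$ and $\mathfrak J_{B,v}=c_v|\det B|_v^{n/2-s_v}W_{B,v}$. The constant $c_v\neq0$ equals $d_v(s_v)$ for almost all $v$.
\item For $\Phi=\otimes\Phi_v\in\bigotimes'A_v$, the series
$$\FF_g(Z)=\sum_{B>0}{\rm N}_{F/\Q}(\det B)^{\kappa/2}\prod_{v\nmid\infty}\mathfrak J_{B,v}(g_v\Phi_v)\ \mathbf e(BZ)$$
define a cusp form $\FF$ of weight $\kappa$. Here $B$ runs over the totally positive definite elements of $\Her(F)$, and $\mathbf e(BZ)=\exp(2\pi i\sum_{v\mid\infty}\tr B_vZ_v)$.
\end{enumerate}
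\end{theorem}

In \cite{Y}, $A_v$ is a representation of the similitude group. The form of $\mathfrak J_{B,v}$ in (2) is forced by the uniqueness of the functional $W_{B,v}$, since for odd $n$ the Levi subgroup of the similitude group is transitive on the non-degenerate $B$. We may rescale finitely many $c_v$ at will. We call any form $\FF$ as in (3) a \emph{lift} of $f$.

If $v$ splits in $E$, we choose a place of $E$ above it and identify $G(F_v)$, $H(F_v)$, $\Her(F_v)$ with $GL_{2n}(F_v)$, $GL_n(F_v)$, $M_n(F_v)$.

\begin{lemma}\label{kirillov}
Suppose that $v$ splits in $E$. There is $\Phi_v\in A_v$, fixed by the block diagonal subgroup $GL_n(\OO_v)\times GL_n(\OO_v)$, such that $B\mapsto\mathfrak J_{B,v}(\Phi_v)$ is the characteristic function of $GL_n(\OO_v)$.
\end{lemma}

\begin{proof}
By (1), the function $B\mapsto\mathfrak J_{B,v}(\Phi)$ is locally constant. Choose $\Phi$ for which it equals $1$ on a non-empty compact open subset $C$ of $GL_n(\OO_v)$. Integrating $n(z)\Phi$ against a suitable Schwartz function multiplies it by the characteristic function of $C$. Now average over $GL_n(\OO_v)\times GL_n(\OO_v)$, which is transitive on $GL_n(\OO_v)$, and rescale.
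\end{proof}

\section{Pullbacks and central values}

Let $V^-$ be $V$ with its form negated. We identify $G$ with $U(W_0)$, where $W_0=V\oplus V^-$, and we write actions on the left. Let $X,X'$ be dual isotropic planes over $E$, and put
$$W=X\oplus W_0\oplus X',\qquad G^\sharp=U(W),\qquad H^\sharp=U(X\oplus V\oplus X').$$
Then $H^\sharp\times U(V^-)\subset G^\sharp$. Let $U$ and $U'$ be the unipotent radicals of the stabilizers of $X$ in $G^\sharp$ and $H^\sharp$. The Levi subgroups are $GL(X)\times G$ and $GL(X)\times H$. The square roots of the modulus characters are respectively
\begin{equation}\label{modulus}
|\det|_E^{\kappa}\qquad\text{and}\qquad|\det|_E^{(\kappa+1)/2}.
\end{equation}
For $u\in U$ put $u_0=(u-1)|_{W_0}\in{\rm Hom}(W_0,X)$. Each $\xi\in{\rm Hom}_E(X,W_0)$ gives a character $\psi_\xi(u)=\psi({\rm Tr}_{E/F}\tr(u_0\xi))$. For a totally isotropic subspace $Y\subset W_0$, let $U_Y$ be the unipotent radical of its stabilizer in $G$.

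\begin{lemma}\label{orbits}
Let $v$ be an inert place. Let $I$ be a subquotient of a representation of $G^\sharp(F_v)$ induced from a character of the Siegel parabolic subgroup. Put $Y=\xi(X)$. The twisted Jacquet module $I_{U,\psi_\xi}$ is zero unless $Y$ is totally isotropic, and in that case $U_Y(F_v)$ acts trivially on it.
\end{lemma}

\begin{proof}
By exactness we may take $I$ to be the full induced representation. It is the space of sections of an equivariant line bundle on the set of Lagrangians $L\subset W_v$. We filter it according to $\dim(L\cap X)$.

Let $L_0$ be the image of $L\cap X^\perp$ in $W_0$; it is a Lagrangian. By Witt's theorem, the fibres of $L\mapsto(L\cap X,L_0)$ are the $U$-orbits. The fibre over $(X_1,L_0)$ contains
$$L=X_1\oplus L_0\oplus(X_1^\perp\cap X').$$
The twisted Jacquet module of a graded piece is the space of sections of a sheaf on the set of pairs $(X_1,L_0)$ \cite[\S2]{BZ}. Its stalk is zero if $\psi_\xi$ is non-trivial on the stabilizer $U_L$. Otherwise the stalk is a line, detected by integration over $U/U_L$ against $\psi_\xi^{-1}$.

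If $u_0\in{\rm Hom}(W_0,X)$ vanishes on $L_0$, its adjoint $u_0^*$ maps $X'$ into $L_0$, and $1+u_0-u_0^*$ lies in $U_L$. So a non-zero stalk requires $Y\subset L_0$, which gives the first assertion.

If $Y\subset L_0$, then $U_Y$ fixes $L$ and acts trivially on the fibre of the line bundle at $L$. It also preserves $\psi_\xi$ and the measure on $U/U_L$. It therefore acts trivially on each stalk, and so on each graded piece. Since $U_Y(F_v)$ is a union of compact subgroups, it acts trivially on $I_{U,\psi_\xi}$.
\end{proof}

\begin{prop}\label{central}
Suppose that \eqref{period} is non-zero for some $\varphi_1,\varphi_2\in\pi$ and some form in the automorphic representation generated by a lift of $f$. Then $L(\half,\Pi\times f)\ne0$.
\end{prop}

\begin{proof}
Choose an irreducible cuspidal summand $\mathcal I$ of that representation, and $\FF\in\mathcal I$ with $\mathcal P(\FF)\ne0$. Let $\Sigma$ be a large finite set of places. For $v\notin\Sigma$, $\mathcal I_v$ is the spherical constituent of $I_v(s_v)$.

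\emph{Step 1: a residual representation of $G^\sharp$.} Consider the Eisenstein series induced from $\tau_E|\det|_E^s\otimes\mathcal I$. The unramified base change of $\mathcal I$ is $\boxplus_{|i|\le(n-1)/2}\,\tau_E|\det|_E^i$. By the Gindikin--Karpelevich formula, the intertwining operator is the product of the local operators at $\Sigma$ and
$$\frac{L^\Sigma(s-\frac{n-1}2,\tau_E\times\tau_E)}{L^\Sigma(s+\frac{n+1}2,\tau_E\times\tau_E)}\cdot\frac{L^\Sigma(2s,\tau_E,{\rm As}^+)}{L^\Sigma(2s+1,\tau_E,{\rm As}^+)}.$$
At $s=\kappa/2$ the first numerator has a pole, and the other three Euler products converge absolutely. A standard local intertwining operator does not vanish identically at any $s$. So the Eisenstein series has a pole at $\kappa/2$. This pole is simple and the residues are square integrable \cite{MW}.

Let $\mathcal R$ be an irreducible summand of the space of residues. Its constant terms along $U$ form a non-zero submodule of the representation induced from $\tau_E|\det|_E^{-\kappa/2}\otimes\mathcal I$. Their restrictions to the Levi subgroup form a non-zero submodule of an irreducible module. By \eqref{modulus}, there are therefore $\Theta\in\mathcal R$ and $0\ne\theta\in\tau_E$ with
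\begin{equation}\label{constant}
\Theta_U(a,g)=|\det a|_E^{\kappa/2}\,\theta(a)\FF(g)\qquad(a\in GL_2(\A_E),\ g\in G(\A)).
\end{equation}

Fix an inert place $v\notin\Sigma$ where $\mathcal R$ is unramified. Up to the Weyl group, the Satake exponents of $\mathcal R_v$ are $s_v+i$ with $|i|\le\kappa/2$. These are the exponents of the degenerate principal series of $G^\sharp(F_v)$ at $s_v$. So Lemma \ref{orbits} applies to $\mathcal R_v$.

Let $\Theta_\xi$ be the Fourier coefficient of $\Theta$ for $(U,\psi_\xi)$. It follows that $\Theta_\xi=0$ unless $Y=\xi(X)$ is totally isotropic, and that $\Theta_\xi$ is then left invariant under $U_Y(F_v)$. It is also left invariant under $U_Y(F)$, hence under $U_Y(\A)$ by density.

\emph{Step 2: the pullback to $H^\sharp$.} Put
$$\Psi(g)=\int_{[U(V^-)]}\Theta(gh)\overline{\varphi_2(h)}\,dh\qquad(g\in H^\sharp(\A)).$$
This is a smooth function of moderate growth on $[H^\sharp]$. Since $U/U'\simeq{\rm Hom}(V^-,X)$,
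$$\Theta_{U'}=\Theta_U+\sum_{0\ne\xi\in{\rm Hom}(X,V^-)}\Theta_\xi .$$
The sum of the absolute values has moderate growth, because $\Theta$ has uniform moderate growth. As $\varphi_2$ is rapidly decreasing, we may integrate orbit by orbit under $U(V^-)(F)$.

The orbit of a non-zero $\xi$ with totally isotropic image $Y$ unfolds to an integral over the quotient of $U(V^-)(\A)$ by the rational stabilizer of $\xi$. The group $U_Y\cap U(V^-)$ is normal in the stabilizer, and it is the unipotent radical of a proper parabolic subgroup of $U(V^-)$. By Step 1 and the cuspidality of $\varphi_2$, the integral vanishes. Thus
\begin{equation}\label{psi}
\Psi_{U'}(g)=\int_{[U(V^-)]}\Theta_U(gh)\overline{\varphi_2(h)}\,dh.
\end{equation}
By \eqref{modulus}, $\Psi_{U'}$ has the single normalized exponent $\frac\kappa2-\frac{\kappa+1}2=-\frac12$.

\emph{Step 3: a pole on $H^\sharp$.} Let ${\rm Eis}(\phi,s)$ be the Eisenstein series on $H^\sharp$ induced from $\tau_E|\det|_E^s\otimes\pi$, and let $\mathcal M(s)$ be its intertwining operator. Write $(\phi,\Psi_{U'})$ for the integral of $\phi\Psi_{U'}$ over the product of a maximal compact subgroup and the norm one adelic quotient of the Levi subgroup. The representation $\tau_E$ is self-dual and $\mathcal P(\FF)\ne0$. So by \eqref{constant} and \eqref{psi} we can choose $\phi$ with $(\phi,\Psi_{U'})\ne0$.

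Let $\Lambda^c$ be the truncation at $\log|\det|_E=c$, with $c$ large. The standard unfolding for ${\rm Re}\,s\gg0$ gives, with suitable measures,
$$\int_{[H^\sharp]}\Lambda^c{\rm Eis}(\phi,s)\,\Psi=\frac{e^{(s-1/2)c}}{s-1/2}\,(\phi,\Psi_{U'})-\frac{e^{-(s+1/2)c}}{s+1/2}\,(\mathcal M(s)\phi,\Psi_{U'}).$$
The truncated series is rapidly decreasing, so this identity continues in $s$. If $\mathcal M(s)$ were holomorphic at $\half$, the Eisenstein series and the left side would be holomorphic there, while the right side would have a pole. Hence $\mathcal M(s)$ has a pole at $\half$.

Now $\mathcal M(s)$ is the product of the local operators at $\Sigma$ and
$$\frac{L^\Sigma(s,\Pi\times\tau_E)}{L^\Sigma(s+1,\Pi\times\tau_E)}\cdot\frac{L^\Sigma(2s,\tau_E,{\rm As}^-)}{L^\Sigma(2s+1,\tau_E,{\rm As}^-)}.$$
(Replacing $\Pi$ by $\Pi^\vee=\Pi^c$ does not change these functions.) By temperedness, the local operators are holomorphic for ${\rm Re}\,s>0$, and the denominators converge absolutely at $s=\half$. The Asai $L$-function has at most a simple pole at $1$. So $L^\Sigma(\half,\Pi\times\tau_E)\ne0$. The omitted local factors are finite and non-zero at $\half$.
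\end{proof}

\section{Computation of the pullback modulo $\fl$}

This section is devoted to the following criterion.

\begin{prop}\label{key}
There is an integer $M\ge1$, depending only on $\pi$, with the following property. Let $\ell$ and $N$ be primes not dividing $M$, such that $N\equiv1\pmod\ell$ and $N$ splits completely in $E$. Let $\fl\mid\ell$. Suppose that $\beta-1\in\OO_\fl^\times$ for every Satake parameter $\beta$ of $\Pi$ at every place above $N$. Then $L(\half,\Pi\times f)\ne0$ for every $\fl$-Eisenstein newform $f$ of level $N$.
\end{prop}

\subsection{Data independent of $\ell$ and $N$}
Let $S$ be a finite set of finite places containing those which divide $2\,{\rm disc}(E)$, those where $T$ is not unimodular, and those where $\pi$ is ramified. Take $\DD,u_1,u_2$ from Lemma \ref{arch}. Let $\varphi_1,\varphi_2\in\pi$ be pure tensors with archimedean components $u_1,u_2$ and equal finite components, spherical outside $S$.

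For $v\in S$, let $\phi_v$ be the positive multiple of the characteristic function of a small lattice for which $\hat\phi_v$ takes the values $0$ and $1$. By \eqref{row}, $\iota(h,1)\in Pwn(z)$ exactly when $z=(2T)^{-1}(h-1)^{-1}(h+1)$. So $h\mapsto\Phi^{\phi_v}_{v,s}(\iota(h,1))$ is supported on a small compact neighbourhood of the central element $-1$, and is positive there for real $s$. If the lattice is small enough, the entire function
$$Z_v(s)=\int_{H(F_v)}\Phi^{\phi_v}_{v,s}(\iota(h,1))\langle\pi_v(h)\varphi_{1,v},\varphi_{2,v}\rangle\,dh$$
therefore satisfies $Z_v(\half)\ne0$.

Fix an open compact subgroup $K_H=\prod K_{H,v}$ of $H(\A_f)$ such that $K_{H,v}=H(\OO_v)$ for $v\notin S$, and such that $\iota(K_{H,v},K_{H,v})$ fixes $\Phi^{\phi_v}_{v,s}$ for $v\in S$ and all $s$.

\subsection{The congruence}
Let $\ell,\fl,N,f$ be as in Proposition \ref{key}, with $\ell$ and $N$ not below $S$. Let $S_N$ be the set of places of $F$ above $N$, and put $\Sigma=S\cup S_N$. For $v\in S_N$ define $\phi_v$ by $\hat\phi_v=\mathbf 1_{GL_n(\OO_v)}$. Order the roots in Section 3 so that
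\begin{equation}\label{roots}
x_v\equiv q_v,\qquad y_v\equiv1\pmod\fl\qquad(v\nmid N).
\end{equation}
Normalize $c_v=d_v(s_v)$ for $v\notin\Sigma$ and $c_v=1$ for $v\in S$. Let $\FF$ be the lift of $f$ attached to $\Phi^\circ_{v,s_v}$ for $v\notin\Sigma$, to $\Phi^{\phi_v}_{v,s_v}$ for $v\in S$, and to the vector of Lemma \ref{kirillov} for $v\in S_N$. We compare it with the Eisenstein series
$$E(g,s)=\prod_{v\notin\Sigma}d_v(s)\sum_{\gamma\in P(F)\backslash G(F)}\Phi_s(\gamma g),\qquad\Phi_s=\Phi_{\infty,s}\otimes\bigotimes_{v\in\Sigma}\Phi^{\phi_v}_{v,s}\otimes\bigotimes_{v\notin\Sigma}\Phi^\circ_{v,s}.$$
In this section, products over $v$ run over finite places.

\begin{lemma}\label{cong}
The series $E(g,s)$ is holomorphic at $s=\half$. There is $c_\infty\ne0$, depending only on $n$ and $F$, such that $\EE=c_\infty^{-1}E(\cdot,\half)$ is a modular form of weight $\kappa$ and $\varpi^{-1}(\FF-\EE)$ is $\fl$-integral for some non-zero $\varpi$ in the maximal ideal of $\OO_\fl$.
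\end{lemma}

\begin{proof}
Let $a\in GL_n(\A_{E,f})$. Put $B_v=B[a_v]$ and $e_v=\ord_v\det B_v$. For $B>0$ the product formula gives ${\rm N}_{F/\Q}(\det B)=|\det a|_E\prod_vq_v^{e_v}$. Also $q_v^{e_v\kappa/2}|\det B_v|_v^{n/2-s_v}=x_v^{e_v}$. By Theorem \ref{lift} and \eqref{siegel}, the $B$-th coefficient of $\FF_{m(a)}$ is
\begin{equation}\label{coefficient}
|\det a|_E^{\kappa/2}\ \prod_{v\in\Sigma}\hat\phi_v(B_v)\ \prod_{v\in S}x_v^{e_v}\ \prod_{v\notin\Sigma}x_v^{e_v}P_{B_v,v}(y_v/x_v).
\end{equation}
Here we used that $\hat\phi_v(B_v)\ne0$ implies $e_v=0$ for $v\in S_N$.

By strong approximation it is enough to study $E(g,s)$ at the points $g=g_\infty m(a)$. Only the big cell contributes there, by the choice of the sections at $S_N$. Poisson summation gives a sum over $B\in\Her(F)$ of products of the integrals $W_{B,v}$. Degenerate $B$ do not occur, because $\hat\phi_v$ vanishes on them for $v\in S_N$.

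For non-degenerate $B$, Shimura \cite[\S4]{Sh} shows that the archimedean integral is entire in $s$, with exponential decay in $B$ locally uniformly in $s$. The finite factors grow polynomially. So the Fourier series converges for all $s$, and $E(g,s)$ is holomorphic at $\half$. By the same reference, the archimedean integral at $s=\half$ vanishes unless $B>0$, and then equals
$$c_\infty\,{\rm N}_{F/\Q}(\det B)^{\kappa-n}\,J(g_\infty,Z_0)^{-1}\,\mathbf e(B\cdot g_\infty Z_0).$$
Since $\kappa-n=1$, it follows from \eqref{levi} and \eqref{siegel} that the $B$-th coefficient of $\EE_{m(a)}$ is \eqref{coefficient} with $(x_v,y_v)$ replaced by $(q_v,1)$.

Suppose that $a$ is trivial at $\ell$. Then $|\det a|_E^{\kappa/2}$ is a rational $\ell$-adic unit. For $v\in S$ the number $x_v$ is an $\fl$-unit. By \eqref{poly}, each factor at $v\notin\Sigma$, including $v\mid\ell$, is a polynomial in $x_v,y_v$ with integer coefficients. Each $x_p$ lies in an extension of degree at most $2$ of the Hecke field of $f$. Hence all the congruences \eqref{roots} hold modulo a square root $\varpi$ of a uniformizer of that field at $\fl$. The lemma follows.
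\end{proof}

\subsection{The period of the Eisenstein series}
For $v\in S_N$ let $k_v\in G(F_v)=GL_{2n}(F_v)$ be the matrix $R$ of \eqref{iota}, which lies in $GL_{2n}(\OO_v)$. Put $k=\prod_{v\in S_N}k_v$. For a modular form $\mathcal G$ of weight $\kappa$, define
$$\lambda(\mathcal G)=\mathcal P\big(g\mapsto(\DD\mathcal G)(gk)\big).$$

\begin{lemma}\label{doubling}
There is $\lambda_0\in\C^\times$, independent of $\ell$ and $N$, such that
$$\lambda(\EE)=\lambda_0\prod_{v\in S_N}\prod_{i=1}^n(1-\beta_{v,i})(1-\beta_{v,i}N^{-1}),$$
where the $\beta_{v,i}$ are the Satake parameters of the representation $\pi_v$ of $GL_n(F_v)$.
\end{lemma}

\begin{proof}
By the doubling identity \cite{GPSR}, for ${\rm Re}\,s\gg0$ the period of $g\mapsto\DD E(gk,s)$ is
$$\prod_{v\notin\Sigma}d_v(s)\int_{H(\A)}\DD\Phi_s(\iota(h,1)k)\langle\pi(h)\varphi_1,\varphi_2\rangle\,dh.$$
We factor the measure and the pairing so that $H(\OO_v)$ has volume $1$ and the spherical vector has norm $1$ for $v\notin S$. The local integral at $v\notin\Sigma$ is $L(s+\half,\Pi_v)/d_v(s)$ \cite{GPSR,LiJ}.

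Let $v\in S_N$ and let $\omega_v$ be the zonal spherical function of $\pi_v$. The matrix $\iota(h,1)k_v=R\diag(h,1)$ has lower block row $(h,1)$. So the local integral is
$$\int_{GL_n(F_v)}\phi_v(h^{-1})|\det h|^{-s-n/2}\omega_v(h)\,dh=\frac{L(s+\half,\pi_v^\vee)}{L(\half-s,\pi_v)}.$$
The equality is the functional equation of Godement and Jacquet \cite{GJ}, in which the zeta integral of $\hat\phi_v$ equals $1$. Dividing by $L(s+\half,\Pi_v)=L(s+\half,\pi_v)L(s+\half,\pi_v^\vee)$ and putting $s=\half$ gives the factor in the statement. Thus the formula holds with
$$\lambda_0=c_\infty^{-1}\,L^S(1,\Pi)\,Z_\infty(\half)\prod_{v\in S}Z_v(\half).$$
No summand of $\Pi$ is a power of the norm, so $L^S(1,\Pi)$ is finite. It is non-zero by Jacquet and Shalika \cite{JS}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $\mathcal A$ be the space of automorphic forms on $H\times H$ which are fixed by $K_H\times K_H$, have the infinitesimal character of $\pi_\infty^\vee\boxtimes\pi_\infty$, and involve only the $K$-types occurring in $\DD\Phi_{\infty,1/2}$. It is finite dimensional, and it does not depend on $\ell$ or $N$.

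By real approximation, an element of $\mathcal A$ is determined by its values on $(H\times H)(\A_f)$. So there are finitely many $h_j\in(H\times H)(\A_f)$ and $b_j\in\C$ such that
$$\int_{[H]\times[H]}\Xi\cdot(\varphi_1\otimes\overline{\varphi_2})=\sum_jb_j\,\Xi(h_j)\qquad\text{for all }\Xi\in\mathcal A.$$
We may take each $h_j$ trivial at almost all places.

Let $M_0$ and $\Omega$ be given by Lemma \ref{integral}. Choose a $\overline\Q$-linear map ${\rm pr}:\C\to\overline\Q$ with ${\rm pr}(\lambda_0)=1$. Let $M$ be divisible by $M_0$, by the primes below $S$, by the primes where some $h_j$ is non-trivial, and by the denominators of the finitely generated groups ${\rm pr}(b_j\Omega)$.

Now let $\ell,\fl,N,f$ be as in the proposition, and put $\mathcal G=\varpi^{-1}(\FF-\EE)$. At $v\in S_N$ both $\FF$ and $\EE$ are fixed by the block diagonal subgroup $GL_n(\OO_v)\times GL_n(\OO_v)$, which equals $k_v^{-1}\iota(K_{H,v},K_{H,v})k_v$. Together with Lemma \ref{arch}(1), this shows that $h\mapsto(\DD\mathcal G)(\iota(h)k)$ belongs to $\mathcal A$. Hence
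$$\lambda(\mathcal G)=\sum_jb_j\,(\DD\mathcal G)(\iota(h_j)k).$$
Lemmas \ref{integral} and \ref{cong} give ${\rm pr}(\lambda(\mathcal G))\in\OO_\fl$. By Lemma \ref{doubling} and $N\equiv1\pmod\ell$,
$${\rm pr}(\lambda(\FF))={\rm pr}(\lambda(\EE))+\varpi\,{\rm pr}(\lambda(\mathcal G))\equiv\prod_{v\in S_N}\prod_{i=1}^n(1-\beta_{v,i})^2\not\equiv0\pmod\fl.$$
So $\lambda(\FF)\ne0$, and Proposition \ref{central} gives $L(\half,\Pi\times f)\ne0$. \qed

\section{Proof of Theorem \ref{main}}

Apply Lemma \ref{descent} to each $\Pi_i$, and denote the resulting fields and isobaric representations again by $E_i$ and $\Pi_i$. It remains to satisfy the hypotheses of Proposition \ref{key} for all $i$ together.

Let $\tilde E$ be the Galois closure of the compositum of the $E_i$. For a large prime $p$ split completely in $\tilde E$, let $\mathcal B(p)$ be the multiset of all Satake parameters of all the $\Pi_i$ at all places above $p$. Its elements are algebraic \cite{Cl} and have absolute value $1$.

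For every $\fl$ there is a continuous representation $\rho_\fl$ of ${\rm Gal}(\overline\Q/\Q)$, over a finite extension of $\Q_\ell$, whose Frobenius eigenvalues at almost all such $p$ are the elements of $\mathcal B(p)$. It is Hodge--Tate at $\ell$, and its weights are the exponents of the $\Pi_i$ up to sign. Indeed, \cite[Theorem 2.1.1]{BLGGT} applies to each cuspidal summand, after a twist by a Hecke character if the degree is even. We undo that twist, normalize to weight $0$, induce to $\Q$, and take the direct sum.

We first claim that for some $p$, no element of $\mathcal B(p)$ is a root of unity. Fix any $\fl$ and regard $\rho_\fl$ as a representation over $\Q_\ell$. Let $\mathfrak a$ be the Lie algebra of its image. By Sen's theorem \cite{Sen}, $\mathfrak a\otimes\C_\ell$ contains an operator whose eigenvalues are the Hodge--Tate weights. These are non-zero, so the determinant does not vanish identically on $\mathfrak a$. The exponential of a small invertible element of $\mathfrak a$ lies in $\rho_\fl({\rm Gal}(\overline\Q/\tilde E))$ and has no root of unity as an eigenvalue. This is an open condition, because only finitely many roots of unity have bounded degree over $\Q_\ell$. The Chebotarev density theorem proves the claim.

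Fix such a $p$ and a number field $k$ containing $\mathcal B(p)$. For $\beta\in\mathcal B(p)$, the numbers $p$ and $\beta$ are multiplicatively independent, since $|\beta|=1$ and $\beta$ is not a root of unity. For every large prime $r$ they are therefore independent modulo $r$-th powers in $k$, and also in $k'=k(\mu_r)$. Fix such an $r>\#\mathcal B(p)$.

The Galois group of $k'(p^{1/r},\mathcal B(p)^{1/r})$ over $k'(p^{1/r})$ is a vector space over $\mathbb F_r$. The stabilizer of each $\beta^{1/r}$ is a proper subspace, and fewer than $r$ proper subspaces cannot cover the space. So there are infinitely many primes of $k'$ modulo which $p$ is an $r$-th power and no $\beta\in\mathcal B(p)$ is.

Let $\fl$ lie above one of these primes, with $\ell$ large, and let $e$ be the order of $p$ modulo $\ell$. The order of each $\beta$ modulo $\fl$ is divisible by a higher power of $r$ than $e$ is. Hence
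\begin{equation}\label{order}
p^e\equiv1,\qquad\beta^e\not\equiv1\pmod\fl\qquad(\beta\in\mathcal B(p)).
\end{equation}

Consider the compositum of $\tilde E(\mu_\ell)$ and the field cut out by a reduction of $\rho_\fl$. Let $\mathcal N$ be the set of large primes whose Frobenius in this field is conjugate to ${\rm Frob}_p^e$. It has positive density. Each $N\in\mathcal N$ splits completely in $\tilde E$ and satisfies $N\equiv1\pmod\ell$. The elements of $\mathcal B(N)$ are $\fl$-integral and congruent to the $e$-th powers of those of $\mathcal B(p)$. By \eqref{order}, Proposition \ref{key} applies to every $\Pi_i$. \qed

\section{Totally real fields and twists of higher degree}

\begin{proof}[Proof of Corollary \ref{real}]
Let $\Pi_i$ be defined over the totally real field $F_i$. Choose an imaginary quadratic field $k$ which is ramified at a prime where all $F_i$ and $\Pi_i$ are unramified. The base change $\Pi_i'$ of $\Pi_i$ to $F_ik$ is cuspidal and critical. If $\eta$ is the character of $F_ik/F_i$, then
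$$L(s,\Pi_i'\times f)=L(s,\Pi_i\times f)\,L(s,(\Pi_i\otimes\eta)\times f).$$
Both factors are holomorphic at $\half$, so Theorem \ref{main} gives the first assertion.

Let $k_i$ be the weight of $g_i$; it is even. For $i\ne j$ the product $g_i\boxtimes g_j$ is a self-dual cuspidal representation of $GL_4$ \cite{Ra}. Its exponents $\pm(k_i+k_j-2)/2$ and $\pm(k_i-k_j)/2$ are distinct non-zero integers. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
Choose a prime $p\equiv1\pmod m$ where $E$ and all $\Pi_i$ are unramified. Let $k\subset\Q(\mu_p)$ be the subfield of degree $m/2$, which is totally real. Then $E'=Ek$ is a CM field, cyclic of degree $m/2$ over $E$. The base changes $\Pi_{i,E'}$ are cuspidal \cite{AC}.

Choose a conjugate self-dual Hecke character $\chi$ of $E'$ with exponents in $\alpha+\Z$. (For $\alpha=\frac12$, multiply a character with integral exponents by one extending the quadratic character of the CM extension.) We take its exponents to be large in absolute value, and to differ by at least $2$ at different embeddings. Then each $\Pi_{i,E'}\otimes\chi$ is critical. Let $f$ be given by Theorem \ref{main} for these representations, and let $\sigma$ be the automorphic induction of $f_{E'}\otimes\chi$ to $E$ \cite{AC}.

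The Galois conjugates of $f_{E'}\otimes\chi$ have different exponents. So $\sigma$ is cuspidal and regular, with exponents in $\alpha+\frac12+\Z$. Moreover
$$L(\half,\Pi_i\times\sigma)=L(\half,(\Pi_{i,E'}\otimes\chi)\times f)\ne0.$$
The local parameters of $\sigma$ have non-trivial monodromy exactly at the places above $N$. Hence different levels $N$ give representations which are not twists of each other.
\end{proof}

\end{document}
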